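\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}

\newcommand{\EE}{\mathbb E}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\SC}{\mathcal C}
\newcommand{\SF}{\mathcal F}
\newcommand{\SK}{\mathcal K}
\newcommand{\1}{\mathbf 1}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{Power-law extinction at the critical point of the KPP equation with branching noise}
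\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the KPP equation with branching noise on the line at the critical value $\theta_c$ of its growth parameter. A solution with compactly supported initial condition is shown to be alive at time $t$ with probability between $ct^{-1/2}$ and $Ct^{-\eps}$, for some $\eps>0$. Thus the critical equation dies out at a polynomial rate, and this rate is not the mean-field one. The survival probability and the equilibrium density are at most a power of $\theta-\theta_c$. The upper bounds on survival remain true when an arbitrary Lipschitz function vanishing at zero is added to the reaction term, and so cover bistable equations. Their proof needs neither additivity nor planarity.
\end{abstract}

\noindent{\bf MSC2020 subject classification.} Primary 60H15; Secondary 60K35, 35R60, 82C27.

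\section{Introduction}

\subsection{Motivation}

This article concerns the critical point of the stochastic partial differential equation
\begin{equation}\label{spde}
 \partial_t u=\partial_{xx}u+\theta u-u^2+g(u)+u^{1/2}\,dW,\qquad t>0,\ x\in\RR .
\end{equation}
Here $u\ge0$, $W$ is space-time white noise, $\theta\in\RR$, and $g:[0,\infty)\to\RR$ is a fixed Lipschitz function with $g(0)=0$. The main example is $g=0$, the KPP equation with branching noise. It describes a population that diffuses, branches and competes locally, and it is the scaling limit of the long range contact process \cite{MT95}. Other choices of $g$ give the reaction term any Lipschitz shape on a bounded range of densities, for instance the bistable shape of an Allee effect.

For $g=0$, Mueller and Tribe \cite{MT94} found a value $\theta_c\in(0,\infty)$ such that compactly supported solutions die out if $\theta<\theta_c$ and may survive if $\theta>\theta_c$. Later work has dealt with the second regime. Horridge and Tribe \cite{HT} identified the translation invariant stationary laws. Tribe \cite{T} constructed travelling waves. Kliem \cite{K17} obtained them from compactly supported solutions conditioned on survival, and proved in \cite{K18} that for every $\theta>\theta_c$ there is a wave of positive deterministic speed. As \cite{K17} points out, little is known close to $\theta_c$. To our knowledge, the literature does not even decide whether survival is possible at $\theta_c$.

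The expected answer is much more precise. Equation \eqref{spde} is the Langevin equation of Reggeon field theory, the continuum description of directed percolation \cite{CS}. At $\theta_c$ the probability to be alive at time $t$ should behave like $t^{-\delta}$ with $\delta\approx0.159$ \cite{J}. For a critical branching process, the mean-field model, $\delta=1$.

On the lattice, extinction at criticality is due to Bezuidenhout and Grimmett \cite{BG} for the contact process and to Bezuidenhout and Gray \cite{BGr} for attractive spin systems; see also \cite{D26}. These proofs give no rate. Duminil-Copin, Tassion and Teixeira \cite{DTT} proved a polynomial rate for planar oriented percolation and for the nearest-neighbour contact process on $\ZZ$. In high dimensions the lace expansion applies \cite{HHS}. Very recently Feng \cite{F} obtained polynomial decay for unoriented percolation in dimensions three and higher. All these quantitative results concern models in which survival means the existence of an open path. We prove a polynomial rate for \eqref{spde}, which for general $g$ is not even subadditive in its initial condition.

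\subsection{Notation and background}

Let $\SC_c^+$ and $\SC_{tem}^+$ be the sets of non-negative continuous functions on $\RR$ with compact support and with subexponential growth, respectively. Put $\la f,h\ra=\int fh\,dx$. Solutions are weak solutions in the sense of \cite{T}.

By \cite[Theorem 2.2]{T}, for $\alpha,\beta\in\SC([0,\infty),\SC_{tem}^+)$ the equation
\begin{equation}\label{tribe}
 \partial_t v=\partial_{xx}v+\alpha+v-\beta v-v^2+v^{1/2}\,dW
\end{equation}
has a solution from every $v_0\in\SC_{tem}^+$. It is unique in law, strong Markov, and its law is continuous in the data. If $v_0$ and $\alpha$ have compact support in space, Girsanov's theorem allows one to add to \eqref{tribe}, or to remove, any predictable drift bounded in absolute value by a constant times $v$ (cf.\ \cite[Section IV.1]{P}). In particular \eqref{spde} is well posed for $u_0=f\in\SC_c^+$.

\begin{notation}
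The law of this solution is $\PP^\theta_f$, or $\PP_f$ when $\theta$ is understood. We write $u_t=u(t,\cdot)$ and
\[
 \tau=\inf\{t:u_t\equiv0\},\qquad R_0(f)=\sup\{x:f(x)>0\},\qquad D_t=\sup\{|x|:u_s(x)>0\text{ for some }s\le t\}
\]
for the extinction time, the right wavefront marker and the \emph{range}. The critical value is
\[
 \theta_c=\theta_c(g)=\inf\{\theta:\PP_f^\theta(\tau=\infty)>0\text{ for some }f\in\SC_c^+\}.
\]
It is finite, by \cite{MT94} and the comparison in Remark \ref{plant}. Constants $c,C$ are positive, may depend on $g$, and need not keep their value between formulas. A subscript $f$ marks dependence on $f$.
\end{notation}

\subsection{Main results}

\begin{theorem}\label{main}
For every Lipschitz function $g$ with $g(0)=0$ there is $\eps\in(0,1]$ such that for all $f\in\SC_c^+$ and $t,x\ge1$,
\[
 \PP_f^{\theta_c}(\tau>t)\le C_f\,t^{-\eps}\qquad\text{and}\qquad
 \PP_f^{\theta_c}\Big(\sup_{s\ge0}R_0(u_s)>x\Big)\le C_f\,x^{-\eps}.
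\]
\end{theorem}

In particular the critical equation dies out. Moreover, survival sets in H\"older continuously.

\begin{corollary}\label{near}
For every such $g$, all $f\in\SC_c^+$, $\theta\in[\theta_c,\theta_c+1]$ and $t\ge1$,
\[
 \PP_f^\theta(\tau>t)\le C_f\big(t^{-\eps}+(\theta-\theta_c)^{\eps/2}\big).
\]
Hence $\PP_f^\theta(\tau=\infty)\le C_f(\theta-\theta_c)^{\eps/2}$.
\end{corollary}

For $g=0$ we also obtain a lower bound, and we can treat arbitrary initial conditions. Let $\mu_t$ be the upper measure of \cite[Proposition 2.2]{K17}, the law at time $t$ of the solution started from $+\infty$. It dominates every solution started in $\SC_{tem}^+$. Denote its density by $\rho_\theta(t)=\int h(0)\,\mu_t(dh)$.

\begin{theorem}\label{kpp}
Let $g=0$. For $f\in\SC_c^+\setminus\{0\}$, $\theta\in[\theta_c,\theta_c+1]$ and $t\ge1$,
\[
 c_f\,t^{-1/2}\le\PP_f^{\theta_c}(\tau>t)\le C_f\,t^{-\eps},\qquad
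 c\,t^{-1/2}\le\rho_\theta(t)\le C\big(t^{-\eps/2}+(\theta-\theta_c)^{\eps/4}\big).
\]
\end{theorem}

So the exponent $\delta$, if it exists, lies in $(0,\frac12]$. At $\theta_c$ the mean density of every solution decays polynomially, and zero is the only stationary state. Above $\theta_c$ every stationary law has density at most $C(\theta-\theta_c)^{\eps/4}$.

Our $\eps$ is not explicit. The existence and the value of $\delta$ remain open. For $g\ne0$ we make no claim about solutions of infinite mass.

\subsubsection{Comparison with the constructions in \cite{BG} and \cite{DTT}}

Bezuidenhout and Grimmett assume survival, choose a large initial block that survives with high probability, and show that it reproduces itself. The cost of creating a block depends on its size in an uncontrolled way. The argument of \cite{DTT} is uniform in the scale, but relies on the fact that two crossing paths can be joined. This fails already for the long range contact process.

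We follow the plan of \cite{BG}, from which we take the square-root trick and the idea of steering. The fixed block is replaced by \emph{a solution conditioned to be alive at a large age $s$}. If the survival probability decays more slowly than a small power, then it is almost constant over long stretches of scales. On such a stretch a solution of age $s$ is likely to live much longer, and a restart argument in the spirit of \cite{D84} finds new solutions of age $s$ inside any solution that stays alive.

The main difficulty is to confine this procedure in space. The support might make excursions that are far longer than the distance over which we can restart, and too brief for restarts made one after the other. We exclude this by starting many solutions simultaneously along such an excursion. All resulting constants are independent of the scale.

The lower bound in Theorem \ref{kpp} adapts a classical argument for the contact process, see \cite{DST}. The use of relative entropy to change the parameter is as in \cite{DM}.

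\subsection{Outline}

Section \ref{s:tools} collects couplings and a priori bounds. Section \ref{s:seeds} shows that a solution cannot live long or travel far without exceeding translates of one fixed function. Restarts from these translates are studied in Section \ref{s:reg} and used in Section \ref{s:range} to bound the range. Section \ref{s:block} proves Theorem \ref{main} and Corollary \ref{near}, and Section \ref{s:dual} proves Theorem \ref{kpp}. Two auxiliary lemmas are proved in the Appendix.

\section{Couplings and a priori bounds}\label{s:tools}

Throughout, $|\theta-\theta_c|\le1$ and $b(u)=\theta u-u^2+g(u)$. Equation \eqref{spde} is invariant under translations and under $x\mapsto-x$. By Girsanov's theorem, the relative entropy on the time interval $[0,t]$ of the law with coefficients $(\theta,g)$ with respect to the law with coefficients $(\theta',g')$ is at most
\begin{equation}\label{entropy}
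 \tfrac12\big(|\theta-\theta'|+\Lip(g-g')\big)^2\int_0^t\EE_f\la u_s,1\ra\,ds ,
\end{equation}
the expectation being taken under the first law.

\begin{remark}[monotonicity and planting]\label{plant}
Let $Y$ solve an equation of the form \eqref{spde} with reaction term $\tilde b\le b$, and let $u_0\ge Y_0$. Given $Y$, let $v$ solve \eqref{tribe} from $u_0-Y_0$, with an independent noise, with $\alpha=(b-\tilde b)(Y)$ and $\beta=2Y$, and with the additional drift $(\theta-1)v+g(Y+v)-g(Y)$. Then $u=Y+v$ solves \eqref{spde}. This is the coupling of \cite{BEP}, see \cite[Section 2]{K17}. It shows that solutions increase stochastically with the initial condition and with the reaction term.

Since $b(0)=0$, a finite sum of solutions with independent noises is a solution for as long as no two of them are positive at the same point. We may take such a sum for $Y$, and we may begin the construction afresh at any stopping time. This permits the following operations, none of which changes the law of $u$. If $u_\sigma\ge f$ at a stopping time $\sigma$, we can \emph{plant} a solution started from $f$ and driven by a new noise, and keep $u$ above it. Several planted solutions can be kept below $u$ while they occupy disjoint sets. At stopping times, a planted solution can be \emph{discarded} or replaced by a smaller function. It may carry its own filtration, for instance one in which further solutions are planted below it.
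\end{remark}

In particular $u$ is dominated by a solution of the equation with $g=0$ and parameter $|\theta_c|+2+\Lip(g)$. Hence \cite[Remark 2.1(ii), Corollary 2.9 and Lemma A.2]{K17} give, for $f,\psi\in\SC_c^+$ and $r,t\ge1$,
\begin{align}
 &\PP_f(\tau>1/2)\le C\la f,1\ra,\label{ext}\\
 &\PP_f\Big(\sup_{s\le1}R_0(u_s)>R_0(f)+r\Big)\le C\la f,1\ra e^{-r^2/16},\label{step}\\
 &\PP_f(D_t\ge C_f\,t)\le e^{-t},\qquad \EE_f\la u_t,\psi\ra\le C\la\psi,1\ra.\label{linear}
\end{align}
Also $\EE_fu_t\le e^{Ct}P_tf$, where $P_t$ is the heat semigroup. Together with \eqref{linear} this yields
\begin{equation}\label{mass}
 \EE_f\la u_t,1\ra\le C_f(1+t),\qquad t\ge0 .
\end{equation}
The dominating equation is subadditive \cite[Remark 2.1(i)]{K17}. If $R_0(f)\le z$, split $f$ into parts supported in $[z-2r,z]$ and in $(-\infty,z-r]$. Then \eqref{ext} and \eqref{step}, applied to the dominating equation, give
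\begin{equation}\label{advance}
 \PP_f(R_0(u_1)>z)\le C\la f,\1_{[z-2r,z]}\ra+C\la f,1\ra e^{-r^2/16}.
\end{equation}

The next two lemmas are proved in the Appendix. Monotonicity of events refers to the pointwise order.

\begin{lemma}\label{fkg}
Let $f\in\SC_c^+$ and let $\chi:\RR\to[0,1]$ be continuous. Let $(v_n)$ be the Markov chain with $v_0=f$ in which, given $v_n$, the state $v_{n+1}$ has the law of $u_1$ under $\PP_{\chi v_n}$. Any two decreasing events depending on finitely many $v_n$ are positively correlated.
\end{lemma}

For $\chi\equiv1$ this chain is the solution at integer times.

\begin{lemma}\label{support}
For all $f,h\in\SC_c^+$ with $f\not\equiv0$ we have $\PP_f(u_1\ge h)>0$.
\end{lemma}

\begin{center}
\framebox{From here on $\theta=\theta_c$, unless another value is named.}
\end{center}

\section{Seeds}\label{s:seeds}

The following lemma fixes a function $\phi$ for the rest of the article. We say that $h$ has a \emph{seed} at $y$ if $h\ge\phi(\cdot-y)$.

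\begin{lemma}\label{seed}
There are an even function $\phi\in\SC_c^+\setminus\{0\}$ and constants $r_0,c>0$ such that for all $f\in\SC_c^+$ and all intervals $J$,
\[
 \PP_f(u_1\text{ has a seed within distance }r_0\text{ of }J)\ge c\,(\la f,\1_J\ra\wedge1).
\]
\end{lemma}

\begin{proof}
First let $f$ be supported in $[-1,1]$ with mass $m=\la f,1\ra\in(0,1]$. We claim that for suitable $\phi$ and $r$,
\begin{equation}\label{cell}
 \PP_f(D_1\le r\text{ and }u_1\text{ has a seed in }[-r,r])\ge cm .
\end{equation}
We begin with the equation with $g=0$ and $\theta=1$. Let $v$ solve it from $v_0\equiv1$. Self-duality \cite[(2.1)]{K17}, concavity and translation invariance give
\[
 \EE_f\big[1-e^{-2\la u_1,1\ra}\big]=\EE\big[1-e^{-2\la f,v_1\ra}\big]\ge am,\qquad a=\EE\big[1-e^{-2v_1(0)}\big]>0 .
\]
By \eqref{ext} it follows that $\PP_f(\la u_1,1\ra>a')\ge am/2$ for some constant $a'>0$. By \eqref{step}, $\PP_f(D_1>r)\le am/8$ for large $r$.

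The laws of $u_{1/2}$ are tight in $\SC(\RR)$ uniformly in the initial condition, by \cite[Lemmas 3.3 and 3.4]{T} (see the proof of \cite[Proposition 2.2]{K17}). The Markov property at time $1/2$ and \eqref{ext} therefore provide a compact set $\SK\ni0$ with $\PP_f(u_1\notin\SK)\le am/8$. The functions in $\SK$ with support in $[-r,r]$ and mass above $a'$ are equicontinuous and have maximum at least $a'/(2r)$. All of them have a seed in $[-r,r]$ if $\phi$ is low and narrow enough. This proves \eqref{cell} for $g=0$ and $\theta=1$.

Let $p\ge am/4$ be the probability just estimated and $q$ the probability of the same event for \eqref{spde}. By \eqref{entropy}, $p\log(p/q)-p\le Cm$. Hence $q\ge cp$, and \eqref{cell} holds in general.

For arbitrary $f$, write $f=\sum_{j\in\ZZ}f_j$ with $f_j\in\SC_c^+$ supported in $[j-1,j+1]$. Keep only the $j$ within distance $1$ of $J$, and scale $f_j$ down to mass $m_j=\la f_j,1\ra\wedge1$. Some residue class modulo $\lceil2r\rceil+1$ has $\sum m_j\ge c(\la f,\1_J\ra\wedge1)$. Plant the $f_j$ of this class, and discard the $j$-th solution when it leaves $[j-r,j+r]$. By \eqref{cell}, one of them produces a seed with probability at least $1-\prod(1-cm_j)$. The lemma follows with $r_0=r+1$.
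\end{proof}

Let $N_n(A)$ be the number of times $i\in\{1,\dots,n\}$ at which $u_i$ has a seed in $A$.

\begin{lemma}\label{many}
There is $c_0>0$ such that $\PP_f(\tau>n,\ N_n(\RR)<c_0n)\le e^{-c_0n}$ for all $f\in\SC_c^+$ and $n\in\NN$. Consequently, if the law of $u_0$ is invariant under reflection, then
\begin{equation}\label{half}
 \PP\big(N_n([0,\infty))\ge c_0n/2\big)\ge\tfrac12\big(\PP(\tau>n)-e^{-c_0n}\big).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{seed} and \eqref{ext}, $\PP_f(N_1(\RR)=1)\ge c\,\PP_f(\tau>1)$ for all $f$. So $\EE_f[e^{-N_1(\RR)};\tau>1]\le e^{-2c_0}$ for some $c_0>0$. Iteration gives $\EE_f[e^{-N_n(\RR)};\tau>n]\le e^{-2c_0n}$, and we apply Markov's inequality.
\end{proof}

\begin{lemma}\label{cross}
There is $m_0\ge4R_0(\phi)$ such that for $m\ge m_0$, $x\ge R_0(\phi)$ and $t\in\NN$,
\[
 \PP_\phi\Big(\sup_{s\le t}R_0(u_s)\ge x+m,\ N_t([x,x+m])=0\Big)\le\Delta(t,m):=Cm^{-1/2}+Ct^2e^{-\sqrt m/16}.
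\]
\end{lemma}

\begin{proof}
Put $\ell=m^{1/4}$, $J=[x+r_0,x+m-r_0]$ and $X_n=\la u_n,\1_J\ra\wedge1$. By Lemma \ref{seed}, the process $\1\{N_n([x,x+m])=0\}\exp(c\sum_{i<n}X_i)$ is a supermartingale. So the probability that there is no seed and $\sum_{n<t}X_n>\ell$ is at most $e^{-c\ell}$.

Let $G$ be the event that $\sup_{s\in[n,n+1]}R_0(u_s)\le R_0(u_n)+\ell$ for all $n<t$. By \eqref{step} and \eqref{mass}, $\PP_\phi(G^c)\le Ct^2e^{-\ell^2/16}$.

Mark at least $m/(4\ell)$ points of $J$, spaced by $3\ell$ and at distance at least $2\ell$ from its ends. Let $z_n$ be the lowest mark that is at least $\max_{i\le n}R_0(u_i)$. Let $A_n$ be the event that $z_n$ exists and $R_0(u_{n+1})>z_n$. On $G$, a solution that reaches $x+m$ by time $t$ passes all marks at integer times, one at a time, so that $\sum_{n<t}\1_{A_n}\ge m/(4\ell)$. By \eqref{advance},
\[
 \PP_\phi(A_n\mid\SF_n)\le CX_n+C\la u_n,1\ra e^{-\ell^2/16}.
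\]
Therefore $\EE_\phi\sum_{n<t}\1_{A_n}\1\{X_0+\dots+X_n\le\ell\}\le C\ell+Ct^2e^{-\ell^2/16}$. By Markov's inequality, the probability that $G$ occurs, $x+m$ is reached and $\sum_{n<t}X_n\le\ell$ is at most $C\ell^2/m+Ct^2e^{-\ell^2/16}$. Add the three bounds.
\end{proof}

\section{Restarts and regeneration}\label{s:reg}

In this and the next two sections the time parameters are integers. Put
\[
 \pi(t)=\PP_\phi(\tau>t),\qquad I(t)=\sum_{n=0}^{t-1}\pi(n)=\EE_\phi[\lceil\tau\rceil\wedge t],\qquad \bar\pi(t)=I(t)/t .
\]
The function $\bar\pi$ is non-increasing and $\bar\pi(t)\ge\pi(t-1)\vee t^{-1}$. Let $\nu_t$ be the law of $u_t$ under $\PP_\phi(\,\cdot\mid\tau>t)$. It is invariant under reflection.

A \emph{trial of length $s$} consists of a solution started from $\phi$ on some filtered space, an integer stopping time $\zeta$ with $1\le\zeta\le s\wedge\lceil\tau\rceil$, and an event in $\SF_\zeta$ called \emph{success}. Fix a finite set of integer times and a closed set of positions, and call seeds at these times and positions admissible. To \emph{restart} the trial inside a solution $u$ means the following. Whenever $u$ has an admissible seed and no trial is running, we plant an independent copy of the trial at such a seed and run it up to its time $\zeta$. We stop at the first success.

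\begin{lemma}\label{wald}
Let $a>0$ be the success probability of the trial, $\Gamma$ the expected number of copies planted, and $N$ the number of times at which $u$ has an admissible seed. For every event $B$ determined by the trial, the probability that some copy succeeds and realises $B$ is $\Gamma\,\PP(\text{success},B)$. Moreover, for $k>0$,
\[
 \Gamma\ge\frac{\PP(N\ge k)}{a+I(s)/k}\qquad\text{and}\qquad\PP(N\ge k,\text{ no success})\le\frac{I(s)}{ak}.
\]
\end{lemma}

\begin{proof}
The $i$-th copy is independent of the event that it is planted. Summing over $i$ proves the first claim, and shows that the expected total running time is at most $\Gamma I(s)$. If there is no success, a copy is started or is running at each of the $N$ times, so the total running time is at least $N$. Thus $\PP(N\ge k,\text{ no success})\le\Gamma I(s)/k$. Both inequalities now follow from $\PP(\text{some success})=\Gamma a\le1$.
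\end{proof}

\begin{definition}\label{regdef}
Let $t\ge1$, $L\ge0$ and $p>0$. We say that $\Reg(t,L,p)$ holds if on some filtered space there are a solution $u$ started from $\phi$, a stopping time $\sigma\in\{t,\dots,2t\}\cup\{\infty\}$, and $\SF_\sigma$-measurable variables $y\ge L$ and $\xi\in\SC_c^+$ such that $u_\sigma\ge\xi(\cdot-y)$ on $\{\sigma<\infty\}$ and, as measures,
\begin{equation}\label{reg}
 \PP(\sigma<\infty,\ \xi\in\cdot\,)\ge p\,\pi(t)\,\nu_t .
\end{equation}
\end{definition}

Thus the solution regenerates a typical survivor of age $t$ at distance at least $L$, with a probability comparable to that of its own survival. By rejecting $\xi$ with a suitable probability depending on $\xi$, we can always achieve equality in \eqref{reg}. The construction is then a trial of length $2t$, with success $\{\sigma<\infty\}$ of probability $p\pi(t)$.

\begin{remark}[increasing the age]\label{age}
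Suppose that the conditions of Definition \ref{regdef} hold with $\sigma\in\{t,\dots,t+r\}\cup\{\infty\}$. Then $\Reg(t',L,p)$ holds for every $t'\ge t\vee r$. Indeed, plant $\xi(\cdot-y)$ at time $\sigma$, run it for a time $t'-t$, and use the Markov property. In particular $\Reg(t,L,p)$ implies $\Reg(t',L,p)$ for $t'\ge t$.
\end{remark}

Fix
\[
 p=\min\big\{\PP_\phi(u_1\ge\phi(\cdot-1)),\ 1/16000\big\},\qquad w(t)=\sup\{L:\Reg(t,L,p)\}.
\]
By Lemma \ref{support}, $p>0$. Planting $\phi(\cdot-1)$ at time $1$ shows that $w(1)\ge1$. The function $w$ is non-decreasing. It is finite, because by the symmetry of $\nu_t$,
\begin{equation}\label{wup}
 \PP_\phi(D_{2t}\ge L)\ge p\,\pi(t)/2\qquad\text{for }L<w(t).
\end{equation}

\begin{lemma}\label{double}
There are integers $K\ge5$ and $t_0$ such that the following holds if $t\ge t_0$ and $\pi(Kt)\ge\bar\pi(t)/2$.
\begin{enumerate}[(a)]
\item $\PP_\phi\big(N_{3t}([L,\infty))\ge c_0t/2\big)\ge p\,\pi(t)/5$ for all $0\le L<w(t)$.
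\item $w(Kt)\ge2w(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The assumption implies
\begin{equation}\label{steady}
 \pi(Kt)\ge\pi(t)/2,\qquad\pi(t)\ge1/(2t),\qquad I(nt)\le nI(t)\le2nt\,\pi(t)\quad(n\in\NN).
\end{equation}
Choose $t_0$ such that $e^{-c_0t}\le1/(20t)$ for $t\ge t_0$. Let $0\le L<w(t)$, and take a construction for $\Reg(t,L,p)$ with equality in \eqref{reg}.

(a) Plant $\xi(\cdot-y)$ at time $\sigma$. A solution with initial law $\nu_t$ lives for a time $t$ with probability $\pi(2t)/\pi(t)\ge1/2$. By \eqref{half} it has seeds in $[0,\infty)$ at $c_0t/2$ or more of these times with probability at least $1/5$. This proves (a).

(b) Restart the construction for $\Reg(t,L,p)$ from the seeds in $\{1,\dots,3t\}\times[L,\infty)$. By (a), \eqref{steady} and Lemma \ref{wald}, $\Gamma\ge(p/5)/(p+8/c_0)$. We obtain a regeneration of age $t$ with $y\ge2L$ and $t\le\sigma\le5t$, with $p$ in \eqref{reg} replaced by
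\[
 p'=\frac{p^2}{5(p+8/c_0)}.
\]
A second restart repairs this loss. After arranging equality in \eqref{reg}, the new construction is a trial of length $5t$ with success probability $p'\pi(t)$. Restart it from the seeds in $\{1,\dots,(K-4)t\}\times[0,\infty)$. By \eqref{half} and \eqref{steady}, $N\ge c_0(K-4)t/2$ with probability at least $\pi(t)/5$. So now
\[
 \Gamma p'\ge\frac{p'/5}{p'+20/(c_0(K-4))}\ge\frac1{10}\ge p,
\]
if $K$ is large enough in terms of $p$ and $c_0$. The resulting regeneration has $y\ge2L$ and $t\le\sigma\le t+Kt$. Remark \ref{age} gives $\Reg(Kt,2L,p)$.
\end{proof}

\begin{corollary}\label{growth}
There are $\kappa>0$ and $\eta\in(0,\kappa/2]$ with the following property. If $1\le r\le T$ and $\bar\pi(r)\le2\bar\pi(T)(T/r)^\eta$, then $w(T)\ge c\,w(r)(T/r)^\kappa$.
\end{corollary}

\begin{proof}
Let $r_i=(2K)^ir$ and let $n$ be maximal with $r_n\le T$. The number of $i<n$ with $\bar\pi(r_{i+1})<\frac34\bar\pi(r_i)$ is at most $(\log2+\eta\log(T/r))/\log(4/3)$. This is at most $n/2+C$ when $\eta$ is small. For the remaining $i$,
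\[
 \pi(Kr_i)\ge2\bar\pi(2Kr_i)-\bar\pi(Kr_i)\ge\bar\pi(r_i)/2 .
\]
Apart from the boundedly many with $r_i<t_0$, each of them has $w(r_{i+1})\ge2w(r_i)$ by Lemma \ref{double}. Take $\kappa=\log2/(2\log(2K))$.
\end{proof}

\section{Estimates on the range}\label{s:range}

We now show that, at suitable times, the range is not much larger than the regeneration distance $w$. Write $S(t,d)=\PP_\phi(D_t\ge d)$. The first step turns a long excursion of the support, however brief, into a regeneration.

\begin{lemma}\label{parallel}
Let $t,k\ge1$ be integers, let $d>0$ and $m=d/(4k)\ge m_0$. Assume that
\begin{equation}\label{sparse}
 \sum_{j=1}^{k-1}\big(S(t,jm/2)+\pi(t)\big)\le\tfrac18\qquad\text{and}\qquad\Delta(t,m)\le\tfrac14S(t,d).
\end{equation}
Then $\Reg\big(t,d/2,kS(t,d)/8\big)$ holds.
\end{lemma}

\begin{proof}
For $1\le i\le k$ let $J_i=d/2+[(2i-2)m,(2i-1)m]\subset[d/2,d]$. Points of $J_i$ and $J_j$ are at least $|i-j|m$ apart. Let $\sigma_i$ be the first time in $\{1,\dots,t\}$ at which $u$ has a seed $y_i\in J_i$, and $\sigma_i=\infty$ if there is none. By symmetry and Lemma \ref{cross},
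\[
 P_i:=\PP_\phi(\sigma_i<\infty)\ge\tfrac12S(t,d)-\Delta(t,m)\ge\tfrac14S(t,d).
\]

Let $Y^1,\dots,Y^k$ be independent solutions started from $\phi$. At time $\sigma_i$ we start $Y^i$, centred at $y_i$, and we follow it until it has age $t$. It is planted in $u$ subject to one rule:
\begin{quote}
$Y^i$ is discarded, possibly at birth, as soon as some other $Y^j$ has been started and has attained range $|i-j|m/2$.
\end{quote}
A discarded solution is still followed, but need no longer lie below $u$. If neither $Y^i$ nor $Y^j$ has been discarded, both have range less than $|i-j|m/2$, so they occupy disjoint sets. Hence Remark \ref{plant} applies. Let $\sigma$ be the first time at which some $Y^i$ is alive at age $t$ without having been discarded. For the least such $i$ put $\xi=Y^i_t$ and $y=y_i$. On $\{\sigma<\infty\}$ we have $t\le\sigma\le2t$, $y\ge d/2$ and $u_\sigma\ge\xi(\cdot-y)$.

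It remains to check \eqref{reg}. For $j\ne i$ let $B_{ij}$ be the event that $Y^j$, whether it is started or not, is alive at age $t$ or has range at least $|i-j|m/2$ by that age. Its probability $q_{ij}=q_{ji}$ satisfies $\sum_{j\ne i}q_{ij}\le1/4$, by \eqref{sparse}. Put
\[
 E_i=\{\sigma_i<\infty\}\setminus\bigcup_{j\ne i}B_{ij}.
\]
The events $E_i\cap\{Y^i_t\not\equiv0\}$ are disjoint, and on the $i$-th of them $\sigma<\infty$ and $\xi=Y_t^i$. The construction makes no use of $Y^i$ before time $\sigma_i$, so $Y^i$ is independent of $E_i$. Therefore
\[
 \PP(\sigma<\infty,\ \xi\in\cdot\,)\ge\sum_i\PP(E_i)\,\pi(t)\,\nu_t .
\]
For the same reason $Y^j$ is independent of each of the events $\{\sigma_i<\infty,\sigma_i\le\sigma_j\}$ and $\{\sigma_j<\infty\}$. These cover $\{\sigma_i<\infty\}$, so $\PP(\sigma_i<\infty,B_{ij})\le(P_i+P_j)q_{ij}$. Summing,
\[
 \sum_i\PP(E_i)\ge\sum_iP_i\Big(1-2\sum_{j\ne i}q_{ij}\Big)\ge\frac12\sum_iP_i\ge\frac{kS(t,d)}8 .\qedhere
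\]
\end{proof}

With $\kappa$ and $\eta$ from Corollary \ref{growth}, call $T$ \emph{regular} if
\begin{equation}\label{regular}
 \pi(T)\ge T^{-\kappa/8}\qquad\text{and}\qquad\bar\pi(r)\le2\pi(T)(T/r)^\eta\quad\text{for all }1\le r\le T.
\end{equation}
For such $T$, Corollary \ref{growth} applies to every $r\le T$. The case $r=1$ gives
\begin{equation}\label{wlow}
 w(T)\ge cT^\kappa .
\end{equation}

\begin{proposition}\label{range}
There is $C_1\ge1$ such that $S(T,C_1w(T))\le\pi(T)/100$ for all sufficiently large regular $T$.
\end{proposition}

\begin{proof}
Suppose that $d_0\ge w(T)$ and $S(T,d_0)>\pi(T)/100$. It suffices to show that $d_0\le Cw(T)$.

Let $d$ maximise the upper semicontinuous function $x\mapsto\sqrt x\,S(T,x)$ on $[0,d_0]$, and put $S=S(T,d)$. Then
\begin{equation}\label{maxi}
 S\ge\frac{\pi(T)}{100}\sqrt{d_0/d},\qquad S(T,x)\le S\sqrt{d/x}\quad\text{for }0<x\le d .
\end{equation}
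Let $t=\inf\{n:\pi(n)\le S/2\}\wedge T$. The range can grow after time $t$ only on $\{\tau>t\}$. Whether $t<T$ or $t=T$, we thus have
\begin{equation}\label{tchoice}
 S(t,d)\ge S/2,\qquad\pi(t)\le100S,\qquad\bar\pi(t)\ge\pi(t-1)>S/2 .
\end{equation}

We apply Lemma \ref{parallel} with $k=\lceil1/(1000S)\rceil\le2/S$. By \eqref{maxi} and \eqref{tchoice}, the sum in \eqref{sparse} is at most
\[
 S\sum_{j=1}^{k-1}\big(\sqrt{8k/j}+100\big)\le108\,S(k-1)\le\tfrac18 .
\]
By \eqref{maxi}, \eqref{wlow} and \eqref{regular},
\[
 m\ge dS/8\ge dS^2/8\ge c\,d_0\,\pi(T)^2\ge cT^{3\kappa/4}.
\]
So $\Delta(t,m)\le CT^{-3\kappa/8}$, whereas $S(t,d)\ge T^{-\kappa/8}/200$. For large $T$ all assumptions of the lemma are satisfied. As $kS(t,d)/8\ge1/16000\ge p$, we conclude that $w(t)\ge d/2$.

If $d$ is much smaller than $d_0$, then $t$ is much smaller than $T$, and $w$ has time to catch up. Indeed, \eqref{regular}, \eqref{tchoice} and \eqref{maxi} give
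\[
 (T/t)^\eta\ge\frac{S}{4\pi(T)}\ge\frac1{400}\sqrt{d_0/d}.
\]
Since $\kappa\ge2\eta$, Corollary \ref{growth} yields $w(T)\ge c\,d\,(T/t)^{2\eta}\ge c\,d_0$.
\end{proof}

\section{The block construction: Proof of Theorem \ref{main} and Corollary \ref{near}}\label{s:block}

We show that slow decay of $\pi$ forces survival at some $\theta<\theta_c$. The first task is to choose a scale.

\begin{lemma}\label{scale}
Let $M\ge2$ and $q\ge1$ be integers and let $\vartheta\in(0,1/2)$. There is $\eps\in(0,1]$ such that, if
\begin{equation}\label{slow}
 \pi(M^J)\ge M^{-\eps J}\quad\text{for infinitely many }J\in\NN,
\end{equation}
then there are arbitrarily large powers $t$ of $M$ for which
\begin{equation}\label{good}
 \pi(Mt)\ge(1-\vartheta)\,\bar\pi(t/M^q),\qquad Mt\text{ is regular},\qquad w(Mt)\le M^4w(t).
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma>0$ be small and $\eps=\gamma/(10\log M)$. Take a large $J$ as in \eqref{slow} and put $a_j=-\log\bar\pi(M^j)$. This sequence is non-decreasing, with $a_0=0$ and $a_J\le\gamma J/10$.

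Call $j\le J$ bad if $a_j-a_i>\gamma(j-i)$ for some $0\le i<j$. Take the largest bad $j$ with a corresponding interval $(i,j]$, then the largest bad index not exceeding $i$, and so on. These disjoint intervals cover the bad indices, so there are at most $a_J/\gamma\le J/10$ of them.

By \eqref{wup}, \eqref{linear} and \eqref{slow}, $w(M^J)\le CM^J$. Hence at most $J/4+C$ indices $j<J$ satisfy $w(M^{j+1})>M^4w(M^j)$. So there is $j\in[J/2,J-2]$ such that $j+2$ is not bad and $t=M^j$ has the last property in \eqref{good}. Then
\[
 \pi(Mt)\ge\frac{M\bar\pi(M^2t)-\bar\pi(Mt)}{M-1}\ge(2-e^\gamma)\,\bar\pi(M^2t),
\]
and therefore $\bar\pi(M^i)\le(2-e^\gamma)^{-1}e^{\gamma(j+2-i)}\pi(Mt)$ for $0\le i\le j+1$. Also $\pi(Mt)\ge\pi(M^J)\ge(Mt)^{-2\eps}$. For $\gamma$ small in terms of $M,q,\vartheta,\kappa$ and $\eta$, these bounds give the first two properties.
\end{proof}

We now fix the parameters. Let $K_1=\lceil120/(pc_0)\rceil$. For an integer $k\ge K$, to be chosen below, put
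\[
 M=6k(K_1+3),\qquad\delta=2^{(1-k)/2},\qquad\vartheta=2^{-k}/10,
\]
and choose $q$ with $M^{-q}\le c_0\delta/12$. Let $\eps$ be given by Lemma \ref{scale}, \emph{assume} \eqref{slow}, and take a large $t$ satisfying \eqref{good}. Set
\[
 s=t/M^q,\qquad T=Mt/3,\qquad L=w(t)/2,\qquad\Lambda=C_1w(3T).
\]
The ratio $\Lambda/L\le2C_1M^4$ grows polynomially in $k$, while $\delta$ decays exponentially.

Let $\chi:\RR\to[0,1]$ be even and continuous, equal to $1$ on $[-\Lambda,\Lambda]$ and to $0$ outside $[-2\Lambda,2\Lambda]$. The \emph{pruned solution} follows \eqref{spde} between integer times and is multiplied by $\chi$ at each integer time.

\begin{lemma}\label{move}
If $t$ is large enough, there are $\theta<\theta_c$ and a non-empty compact set $\SK^+\subset\SC_c^+\setminus\{0\}$ of functions supported in $[-\Lambda,\Lambda]$, with mirror image $\SK^-$, such that the following holds. For every $f\in\SK^+$ and either sign $\pm$, the pruned solution with parameter $\theta$ started from $f$ has both of the following properties with probability at least $1-6\delta$.
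\begin{enumerate}[(i)]
\item It vanishes outside $[-3\Lambda,3\Lambda]$ up to time $2T$.
\item At some integer time in $(T/2,2T]$ it dominates $h(\cdot-y)$ for some $h\in\SK^\pm$ and $y\in[L,3\Lambda]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Steps 1--3 concern the unpruned solution at $\theta_c$. By \eqref{good}, Lemma \ref{double} and \eqref{steady} apply to $t$, and $\pi(s)\ge\bar\pi(s)/2\ge1/(2s)$.

\emph{Step 1: a surviving solution moves.}
Let $H^\pm$ be the increasing event that $u$ has a seed in $\pm[L,\infty)$ at $c_0t/2$ or more integer times in $(T/2,T]$. We claim that
\begin{equation}\label{either}
 \PP_f\big(\tau>T,\text{ neither }H^+\text{ nor }H^-\big)\le2^{-k}\qquad\text{for all }f\in\SC_c^+ .
\end{equation}
Split $(T/2,T]$ into $k$ periods of length $(K_1+3)t$. During the first $K_1t$ time units of a period, restart from arbitrary seeds the trial of length $3t$ whose success is the event of Lemma \ref{double}(a). At seeds in $(-\infty,0)$ use its mirror image. A success produces, within the period, the seeds required for $H^+$ or for $H^-$. By Lemmas \ref{many} and \ref{wald}, whatever the state at the start of the period, the probability of surviving it without a success is at most
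\[
 e^{-c_0K_1t}+\frac{6t\,\pi(t)}{(p\,\pi(t)/5)\,c_0K_1t}\le\frac12 .
\]
The Markov property gives \eqref{either}.

\emph{Step 2: choice of $\SK^\pm$.}
Consider the reflection invariant set of those $f\not\equiv0$ for which
\begin{equation}\label{typical}
 \PP_f(\tau\le T)\le2^{-k},\qquad\PP_f(D_{2T}\ge\Lambda)\le\tfrac12,\qquad\la f,1\ra\le T^3 .
\end{equation}
Such $f$ are supported in $[-\Lambda,\Lambda]$. The $\nu_s$-averages of the three left-hand sides are at most
\[
 1-\frac{\pi(s+T)}{\pi(s)}\le\vartheta,\qquad\frac{S(3T,\Lambda)}{\pi(s)}\le\frac1{100},\qquad\frac{Cs}{\pi(s)}\le Cs^2,
\]
by \eqref{good}, Proposition \ref{range} and \eqref{mass}, respectively. By Markov's inequality, \eqref{typical} has $\nu_s$-probability at least $4/5$. For $f$ satisfying \eqref{typical}, Lemma \ref{fkg} and \eqref{either} give
\[
 (1-\PP_f(H^+))(1-\PP_f(H^-))\le2\cdot2^{-k}=\delta^2 .
\]
One of the two factors is therefore at most $\delta$. By symmetry and inner regularity there is a compact set $\SK^+$ with $\nu_s(\SK^+)\ge1/3$ whose elements satisfy \eqref{typical} and $\PP_f(H^+)\ge1-\delta$.

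\emph{Step 3: regeneration.}
Let $f\in\SK^+$ and fix the sign. Restart, from the seeds in $(T/2,T]\times[L,\infty)$, the trial of length $s$ that succeeds if its state at age $s$ lies in $\SK^\pm$. By Lemma \ref{wald}, the probability that $H^+$ occurs without a success is at most
\[
 \frac{2s\,\pi(s)}{(\pi(s)/3)(c_0t/2)}=\frac{12s}{c_0t}\le\delta .
\]
Let $E$ be the increasing event in (ii), without the restriction $y\le3\Lambda$. We have shown that $\PP_f(E^c)\le2\delta$.

\emph{Step 4: pruning.}
Let $\widehat\PP_f$ be the law of the pruned solution at $\theta_c$. Let $F$ be the event that at all integer times up to $2T$ the state, before multiplication by $\chi$, is supported in $[-\Lambda,\Lambda]$. Both $F$ and $E^c$ are decreasing events of the chain in Lemma \ref{fkg}. The two laws agree on $F$, and $\PP_f(F)\ge1/2$ by \eqref{typical}. So
\[
 \tfrac12\widehat\PP_f(E^c)\le\widehat\PP_f(E^c\cap F)=\PP_f(E^c\cap F)\le2\delta .
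\]
For the pruned solution the bound $y\le3\Lambda$ is automatic, so (ii) fails with probability at most $4\delta$. By \eqref{step}, \eqref{linear} and \eqref{typical}, (i) fails with probability at most $C(T^3+T\Lambda)e^{-\Lambda^2/16}$. By \eqref{wlow} this is below $\delta$ for large $t$.

Finally fix $t$ and lower $\theta$. As in \eqref{entropy}, the relative entropy of the two pruned laws on $[0,2T]$ is at most $C(\theta_c-\theta)^2T^3e^{CT}$, uniformly in $f\in\SK^+$. For $\theta$ close to $\theta_c$, Pinsker's inequality shows that no probability changes by more than $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We continue to assume \eqref{slow}, and show that for large $k$ survival is possible at the parameter $\theta<\theta_c$ of Lemma \ref{move}.

\emph{Moves.} A move starts from a translate of some $f\in\SK^+\cup\SK^-$ and from a requested sign. We run the solution, pruned around the current centre, until (ii) or its mirror image first occurs. Then we keep only the function $h(\cdot-y)$, which can be chosen measurably because $\SK^\pm$ is compact. The move fails, and is stopped, if (i) is violated first or if time $2T$ passes without (ii). This has probability at most $6\delta$. A successful move takes a time in $(T/2,2T]$. It shifts the centre by an amount in $[L,3\Lambda]$, to the right from $\SK^+$ and to the left from $\SK^-$, and it ends in the requested class.

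\emph{Steering.} Fix a target point. Let $x_i$ be the position of the centre relative to the target after $i$ moves. In the move starting from $x_i$, request $\SK^-$ if $x_i\ge0$ and $\SK^+$ otherwise. If $i\ge1$ and $|x_i|>3\Lambda$, then $x_{i-1}$ has the sign of $x_i$, so the next move goes towards the target. Hence
\[
 |x_{i+1}|\le\max\{|x_i|-L,\ 6\Lambda\}\qquad\text{for }i\ge1 .
\]
If $|x_0|\le18\Lambda$, it follows that $|x_i|\le21\Lambda$ for all $i$, and that $|x_i|\le6\Lambda$ for $i\ge n_0:=\lceil15\Lambda/L\rceil+1$.

\emph{Blocks.} Let $T'=2T(n_0+1)$. A site $(j,n)\in\ZZ^2$ with $n\ge0$ and $j+n$ even is \emph{occupied} if, at some integer time in $[nT',nT'+2T]$, the solution $u$ dominates $h(\cdot-y)$ with $h\in\SK^+\cup\SK^-$ and $|y-12\Lambda j|\le6\Lambda$. It is \emph{closed} if it is occupied and one of $(j\pm1,n+1)$ is not. Otherwise it is \emph{open}.

A \emph{journey} from an occupied site plants $h(\cdot-y)$ at the first such time and steers towards one of the targets $12\Lambda(j\pm1)$. It ends with the first move completed at or after time $(n+1)T'$, or when a move fails. A successful journey has between $n_0$ and $4n_0+5$ moves, and so makes the target site occupied. A journey fails with probability at most $\gamma'=6\delta(4n_0+5)$. It stays within distance $36\Lambda$ of $12\Lambda j$ and ends before time $(n+2)T'$.

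Take $l$ sites at mutual $\ell^\infty$-distance greater than $6$, and choose one target for each. Any two of the corresponding journeys are separated in time or in space. By Remark \ref{plant} they can all be planted in $u$, with independent noises. List them in the order in which they start. Given its initial state and the entire course of the earlier journeys, each fails with probability at most $\gamma'$. Summing over the choices of targets, the $l$ sites are all closed with probability at most $(2\gamma')^l$.

Since $n_0\le Ck^4$, we can fix $k$ such that $2\gamma'$ is below any given absolute constant. This choice does not depend on $t$, and it determines $\eps$. By the percolation theorem for dependent oriented site percolation \cite[Theorem 4.1]{D95}, whose hypothesis is the bound just proved, there is then with positive probability an infinite oriented path of open sites from $(0,0)$. If $u_0\in\SK^+$, all sites of this path are occupied, and so $\tau=\infty$. This contradicts $\theta<\theta_c$.

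Hence \eqref{slow} is false, and by monotonicity $\pi(t)\le Ct^{-\eps}$ for all $t\ge1$. For $f\in\SC_c^+$ we have
\[
 \PP_\phi(u_1\ge f)\,\PP_f(\tau>t)\le\PP_\phi(\tau>t+1),
\]
so Lemma \ref{support} gives the first claim. The second follows from the first and \eqref{linear}, applied with $t=x/C_f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{near}]
Relative entropy dominates the squared Hellinger distance. By \eqref{entropy} and \eqref{mass},
\[
 \PP_f^\theta(\tau>t)\le2\,\PP_f^{\theta_c}(\tau>t)+C_f(\theta-\theta_c)^2t^2 .
\]
With Theorem \ref{main} this proves the claim for $t\le(\theta-\theta_c)^{-1/2}$. For larger $t$ use monotonicity in $t$.
\end{proof}

\section{Self-duality and the lower bound: Proof of Theorem \ref{kpp}}\label{s:dual}

Let $g=0$ and $\theta\in[\theta_c,\theta_c+1]$. We use the following facts from \cite[Section 2]{K17}. For independent solutions $u$ and $v$,
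\[
 \EE\big[e^{-2\la u_{2t},v_0\ra}\big]=\EE\big[e^{-2\la u_t,v_t\ra}\big].
\]
The solution $u^*$ started at time $1$ with law $\mu_1$ has the translation invariant law $\mu_t$ at time $t$, and
\begin{equation}\label{upper}
 \PP_f(\tau>t)=\EE\big[1-e^{-2\la u_t^*,f\ra}\big]\le2\la f,1\ra\,\rho_\theta(t).
\end{equation}
Moreover $\rho_\theta(1)\le C$. Replacing $f$ by $\lambda f$ in \eqref{upper} and letting $\lambda\downarrow0$ shows that $\rho_\theta$ is non-increasing.

\begin{lemma}\label{compare}
For integers $n\ge1$ we have $\rho_\theta(n+1)^2\le C\,\rho_\theta(n)\,\PP^\theta_\phi(\tau>n)$.
\end{lemma}

\begin{proof}
Taking expectations in the weak form of \eqref{spde} gives
\[
 \int_n^{n+1}\EE[u_r^*(0)^2]\,dr=\theta\int_n^{n+1}\rho_\theta(r)\,dr+\rho_\theta(n)-\rho_\theta(n+1)\le C\rho_\theta(n).
\]
So for some $r\in[n,n+1]$ the variable $X=\la u_r^*,\phi\ra$ satisfies $\EE X+2\EE X^2\le C\rho_\theta(n)$ and $\EE X\ge c\rho_\theta(n+1)$. By \eqref{upper} and the Cauchy--Schwarz inequality,
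\[
 \PP^\theta_\phi(\tau>n)\ge\EE\big[1-e^{-2X}\big]\ge\EE\Big[\frac{2X}{1+2X}\Big]\ge\frac{2(\EE X)^2}{\EE X+2\EE X^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{kpp}]
The upper bounds follow from Theorem \ref{main}, Corollary \ref{near} and Lemma \ref{compare}. By monotonicity in $\theta$ it suffices to prove the lower bounds at $\theta_c$. Write $\rho=\rho_{\theta_c}$.

Let $f$ be supported in $[-1,1]$ with mass $m$. Let $\psi\in\SC_c^+$ and $v_0=\lambda\psi$. By self-duality and \eqref{upper},
\[
 \EE_f\big[1-e^{-2\lambda\la u_{2t},\psi\ra}\big]\le\PP_f(\tau>t)\,\PP_{\lambda\psi}(\tau>t)\le4\lambda m\la\psi,1\ra\rho(t)^2 .
\]
Letting $\lambda\downarrow0$ gives $\EE_f\la u_{2t},\psi\ra\le2m\la\psi,1\ra\rho(t)^2$. By the heat kernel bound, the expected mass of $u_{2t}$ outside $[-Ct,Ct]$ is at most $m/4$. Hence, for a constant $C_2$ and all $t\ge1$,
\[
 \EE_f\la u_{2t},1\ra\le\big(C_2\,t\,\rho(t)^2+\tfrac14\big)\,m .
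\]

Suppose that $C_2t\rho(t)^2\le1/4$ for some $t\ge1$. In the coupling of Remark \ref{plant}, raising the parameter to $\theta>\theta_c$ adds at most $2t(\theta-\theta_c)e^{2\theta t}m$ to the expected mass at time $2t$. So for some $\theta>\theta_c$,
\[
 \EE^\theta_f\la u_{2t},1\ra\le\tfrac34\la f,1\ra
\]
for all $f$ supported in $[-1,1]$. By translation invariance and subadditivity this extends to all $f\in\SC_c^+$. Iteration and \eqref{ext} then give extinction at $\theta$, which is impossible. Thus $\rho(t)\ge ct^{-1/2}$.

In particular, for every large integer $t$ there is an integer $n\in[t,2t]$ with $\rho(n+1)\ge\rho(n)/2$. Lemma \ref{compare} gives $\pi(t)\ge\pi(n)\ge c\rho(n+1)\ge ct^{-1/2}$. Finally $\PP_f(\tau>t+1)\ge\PP_f(u_1\ge\phi)\,\pi(t)$, and Lemma \ref{support} completes the proof.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{fkg}]
Call a law associated if any two bounded increasing functions are positively correlated under it. We first show that the law of $u_1$ under $\PP_f$ is associated. The argument is that of \cite[Theorem A.4]{CKNP}; for H\"older noise coefficients see also \cite{MP}.

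Replace $u^{1/2}$ by the Lipschitz function $\sigma_n(u)=u^{1/2}\wedge nu$, and $b(u)$ by $b(u\wedge n)$. The resulting equation has a unique strong solution $u^{(n)}$, which is non-negative \cite{Sh}. For $t>s$, its Malliavin derivative at $(s,y)$ solves a linear stochastic heat equation with bounded adapted coefficients, started from $\sigma_n(u^{(n)}_s(y))\delta_y$. It is therefore non-negative; the drift only adds a bounded potential to the equation treated in \cite{CKNP}. For smooth increasing functions $F,G$ of finitely many values $u_1^{(n)}(x_i)$, with bounded derivatives, the Clark--Ocone formula gives
\[
 \mathrm{Cov}(F,G)=\EE\int_0^1\!\!\int\EE[\mathsf D_{s,y}F\mid\SF_s]\,\EE[\mathsf D_{s,y}G\mid\SF_s]\,dy\,ds\ge0 .
\]
Comparison with a linear drift bounds all moments of $u^{(n)}$ uniformly in $n$. As in the usual construction of weak solutions \cite{Sh,T}, the sequence is therefore tight and its limit points solve \eqref{spde}. By uniqueness in law, $u^{(n)}_1$ converges in law to $u_1$. So the finite-dimensional marginals of $u_1$ are associated.

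For a compact set $\SK\subset\SC(\RR)$, the set of functions dominating some element of $\SK$ is a decreasing intersection of increasing cylinder sets. By inner regularity, any two increasing Borel events are thus positively correlated under the law of $u_1$.

The chain $(v_n)$ therefore has associated transition laws. Its kernel is stochastically increasing by Remark \ref{plant}. Let $F,G$ be bounded increasing functions of $v_0,\dots,v_n$, and let $\mathcal G=\sigma(v_0,\dots,v_{n-1})$. Then $\EE[FG\mid\mathcal G]\ge\EE[F\mid\mathcal G]\,\EE[G\mid\mathcal G]$, and both factors are increasing functions of $v_0,\dots,v_{n-1}$. Induction on $n$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{support}]
The integral $\int_0^1\!\int u^{-1}b(u)^2\1\{u>0\}\,dx\,ds$ is finite for every continuous path with bounded support. By Girsanov's theorem, $\PP_f$ is therefore equivalent on $[0,1]$ to the law of the equation without reaction term. It suffices to treat the latter, which is the density of super-Brownian motion.

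Its state at time $1$ is the sum of a Poisson collection of clusters with finite intensity $Q$ \cite[Section II.7]{P}. With positive probability there is exactly one cluster, so $Q$-almost every cluster has a continuous density $v$. Since $\int v(x)\,Q(dv)=P_1f(x)>0$, every $x$ has a neighbourhood $U_x$ and a number $a_x>0$ with $Q(v\ge a_x\text{ on }U_x)>0$. Cover the support of $h$ by finitely many $U_x$. With positive probability the collection contains, for each of them, at least $\|h\|_\infty/a_x$ clusters with this property. In that case $u_1\ge h$.
\end{proof}

\end{document}
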